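\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\overline{\partial}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{remark}{Remark}[subsection]

\begin{document}

\title{The H\"older threshold in the planar Calder\'on problem
with complex conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\medskip

\noindent{\small{\bf Abstract.} We consider the equation
$\dv(\gamma\nabla u)=0$ on a bounded Lipschitz planar domain, where $\gamma$ is
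a complex function with positive real part. We prove that the
Dirichlet-to-Neumann map determines $\gamma$ in the H\"older class $C^\alpha$
if $\alpha>1/2$, and does not if $\alpha<1/2$, even arbitrarily close to a
constant. In particular, the theorem of Astala and P\"aiv\"arinta does not
extend to complex conductivities. Unique continuation also fails for
$\alpha<1/2$.}

\section{Background and motivation}

Calder\'on's problem \cite{Ca} asks whether the coefficient of
\begin{equation}\label{div}
\dv(\gamma\nabla u)=0
\end{equation}
is determined by voltage and current measurements on the boundary of a domain.
For positive $\gamma$ in the plane the answer is yes. This was proved by Nachman
\cite{Na} for coefficients with two derivatives, by Brown and Uhlmann \cite{BU}
with one derivative, and by Astala and P\"aiv\"arinta \cite{AP} for all
measurable $\gamma$ bounded away from $0$ and $\infty$.

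Impedance tomography is performed with alternating currents. The coefficient is
then an \emph{admittivity}: a complex function whose real part is the
conductivity and whose imaginary part is the permittivity times the frequency.
Less is known in this case. Francini \cite{Fr} proved uniqueness for twice
differentiable $\gamma$ with small imaginary part, and Bukhgeim's method
\cite{Bu} removed the smallness condition. Lakshtanov, Tejero and Vainberg
\cite{LTV} reached Lipschitz admittivities, which is the best result on the
H\"older scale that we know of. See also \cite{Po} on admittivities with regular
jumps, and \cite{Fe} for recent progress on planar Schr\"odinger operators with
$L^p$ potentials. To our knowledge it has remained open whether the theorem of
\cite{AP} holds for complex $\gamma$.

We show that it does not, and we find the critical H\"older exponent. Uniqueness
holds in $C^\alpha$ for $\alpha>1/2$ and fails for $\alpha<1/2$. The value
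$\alpha=1/2$ is not decided here. In dimension three, nonuniqueness for bounded
measurable real conductivities was recently obtained in \cite{OA}; see also
\cite{Hol} on scalar H\"older conductivities. In the plane, by \cite{AP}, only
the imaginary part of $\gamma$ can be responsible for such a failure.

Our starting point is the method by which Baratchart, Leblond, Rigat and Russ
\cite{BLRR} studied Hardy spaces of solutions to \eqref{div}. For real Lipschitz
$\gamma$ they combine $u$ and its conjugate $v$ into a solution $f=u+iv$ of the
conjugate Beltrami equation $\db f=\nu\overline{\partial f}$. Following Bers and
Nirenberg \cite{BN}, they pass to $w=\gamma^{1/2}u+i\gamma^{-1/2}v$, which moves
the coefficient to a term of order zero. They then factor $w$ as $e^s$ times a
holomorphic function, and deduce uniqueness and density theorems for traces.

For complex $\gamma$, the function $g=u-iv$ is no longer the complex conjugate of
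$f$. One gets a system, and a factorization of $f$ is to be expected only where
$f$ dominates $g$, and conversely. We use this factorization as an ansatz, for
$f$ and $g$ in turn, on a sequence of shrinking annuli. The outcome is a solution
of \eqref{div} with one pole and bounded support. Passing through ever higher
frequencies is the device of Pli\'s, Miller and Meshkov \cite{Pl,Mi,Me}, and
planar elliptic systems without unique continuation appear in \cite{IVV}. The
difficulty here is that a single scalar coefficient must serve both equations.
We then use this solution to deform $\gamma$ without changing the boundary
measurements. The deformation is a double Moutard transformation. Its algebra is
classical, see \cite{TT}, and \cite{GN} for the conductivity equation.

For uniqueness we use the substitution $w$ itself, which still makes sense for
$\alpha>1/2$ although the term of order zero is then a distribution. The problem
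becomes one of density of traces, on the diagonal of $\C^2$, of functions which
solve an equation in each variable. We treat it by weighted $L^2$ estimates
\cite{Ho}, in the spirit of the approximation theorem of H\"ormander and Wermer
on totally real manifolds \cite{HW}.

\section{Notations for function spaces}

We write $\D_r$ for the open disk of radius $r$ about $0$, with $\D=\D_1$ and
$\T=\partial\D$. We put $\partial^+=\db$ and $\partial^-=\partial$. The dot
product and the distributional pairing $\langle\cdot,\cdot\rangle$ are bilinear.
On $1$-forms, $*dx=dy$ and $*dy=-dx$. Functions are complex valued, and $c,C$ are
positive constants which may change from line to line.

\subsection{H\"older spaces}
For $0<\alpha<1$, let $[a]_\alpha=\sup|a(z)-a(z')|/|z-z'|^\alpha$ and
$\|a\|_{C^\alpha}=\|a\|_\infty+[a]_\alpha$.

\subsection{Sobolev spaces}
The symbol $H^{s,r}$, $1<r<\infty$, denotes the Bessel potential space, and
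$H^s=H^{s,2}$. No Hardy space occurs below. For $t\ge1$ we set
$\|F\|_{H^s_t}=\|(t^2-\Delta)^{s/2}F\|_{L^2}$. Besides the Sobolev embeddings and
complex interpolation, we use the multiplier theorem \cite[Sec.~2.8.2]{Tr}:
\begin{equation}\label{mult}
\|aF\|_{H^{s,r}}\le C\|a\|_{C^\alpha}\|F\|_{H^{s,r}},\qquad |s|<\alpha .
\end{equation}

\section{Three forms of the equation}

\subsection{An elliptic equation with complex coefficient}
Let $\Omega\subset\C$ be a bounded Lipschitz domain. An admittivity is a function
$\gamma\in L^\infty(\Omega)$ with $\operatorname{Re}\gamma\ge c>0$. By the
Lax--Milgram lemma, \eqref{div} has a unique solution $u\in H^1(\Omega)$ with
given trace. The Dirichlet-to-Neumann map is defined by
\[
\langle\Lambda_\gamma(u|_{\partial\Omega}),\phi|_{\partial\Omega}\rangle
=\int_\Omega\gamma\nabla u\cdot\nabla\phi,\qquad \phi\in H^1(\Omega).
\]
Solutions are $C^1$ where $\gamma$ is H\"older continuous, and smooth where
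$\gamma$ is smooth \cite{Mo}. On a connected open set where $\gamma$ is smooth, a
solution which vanishes on a disk vanishes identically \cite{Ar}.

\subsection{The conjugate Beltrami system}
A \emph{conjugate} of $u$ is a function $v$, also written $u^*$, such that
\begin{equation}\label{conj}
dv=\gamma*du,\qquad\mbox{that is,}\qquad
\partial^\pm v=\pm i\gamma\,\partial^\pm u .
\end{equation}
On a disk, $u\in H^1_{loc}$ solves \eqref{div} if and only if it has a conjugate.
In terms of $f=u+iv$, $g=u-iv$ and $\nu=(1-\gamma)/(1+\gamma)$, equation
\eqref{conj} reads
\begin{equation}\label{CB}
\db f=\nu\,\db g,\qquad \partial g=\nu\,\partial f .
\end{equation}
This system is conformally invariant. When $u,v,\gamma$ are real, it is the
equation of \cite{AP,BLRR}.

\subsection{The link with Dirac systems}
Let $1/2<\alpha<1$. We denote by $\cQ^\alpha$ the space of distributions
$q=\dv\Theta$, where $\Theta$ is a $C^\alpha$ vector field with compact support in
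$\D$. Such a $q$ lies in $H^{-s}$ for $s>1-\alpha$. Define
$qF=\dv(\Theta F)-\Theta\cdot\nabla F$. Then
\begin{equation}\label{q1}
\|qF\|_{H^{s-1,r}}\le C[\Theta]_\alpha\|F\|_{H^{s,r}},\qquad 1-\alpha<s<\alpha .
\end{equation}
Indeed, let $\Theta_1$ be the mollification of $\Theta$ at scale $1$. Both
$\|\nabla\Theta_1\|_\infty$ and $\|\Theta-\Theta_1\|_{C^\alpha}$ are at most
$C[\Theta]_\alpha$, and \eqref{mult} applies to $\Theta-\Theta_1$. The support of
$\Theta$ plays no role in this, so a dilation gives
\begin{equation}\label{q2}
|\langle qF,G\rangle|\le C[\Theta]_\alpha\,t^{-\alpha}
\|F\|_{H^{1/2}_t}\|G\|_{H^{1/2}_t}.
\end{equation}
A \emph{potential} $Q$ is a pair $(q_+,q_-)$ of elements of $\cQ^\alpha$. For
$w=(w_+,w_-)$ we put
\[
(Dw)_\pm=\partial^\pm w_\pm,\qquad (Qw)_\pm=q_\pm w_\mp .
\]
Solutions of $(D-Q)w=0$ are always taken in $H^{1/2}_{loc}$. By Lemma \ref{local}
below, they lie in $C^\beta_{loc}$ for every $\beta<\alpha$. The next statement
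extends the substitution of \cite{BN,BLRR}. It is proved in the Appendix.

\begin{proposition}\label{link}
Let $\theta\in C^\alpha$, $\alpha>1/2$, have compact support in $\D$. Put
$\gamma=e^{2\theta}$ and $q_\pm=\partial^\pm\theta$. On any open set, the formula
\begin{equation}\label{subst}
w_\pm=e^{\theta}u\pm ie^{-\theta}v
\end{equation}
is a bijection from the $H^1_{loc}$ solutions $(u,v)$ of \eqref{conj} onto the
solutions of $(D-Q)w=0$.
\end{proposition}

\section{Statement of the results}

\subsection{Failure of unique continuation}

\begin{theorem}\label{thmUC}
Let $0<\alpha<1/2$ and $0<\e<1/2$. There are a function $\gamma$ on $\C$ and a
solution $(p,p^*)$ of \eqref{conj}, of class $C^1$ in $\C\setminus\{0\}$, with the
following properties.
\begin{itemize}
\item[$(a)$] $\|\gamma-1\|_{C^\alpha}<\e$, the function $\gamma$ is smooth off $\T$,
and $\gamma=1$ near $0$ and outside $\D$. Its modulus of continuity is
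$O(r^{1/2}\log(1/r))$ as $r\to0$.
\item[$(b)$] $p=p^*=0$ outside $\D$.
\item[$(c)$] Near $0$, $p$ and $p^*$ are meromorphic with a pole of order $k\ge1$
at $0$.
\item[$(d)$] On some open annulus in $\D\setminus\{0\}$, $\gamma=1$ and neither
$p+ip^*$ nor $p-ip^*$ has a zero.
\end{itemize}
\end{theorem}

The proof is given in Section \ref{secUC}.

\subsection{Nonuniqueness below the exponent $1/2$}

\begin{theorem}\label{thmNU}
Let $\Omega$ be a bounded Lipschitz domain, $B\subset\Omega$ a closed disk,
$0<\alpha<1/2$ and $\e>0$. There is a family $(\gamma_\lambda)_{\lambda\in\D}$ of
pairwise distinct admittivities such that $\|\gamma_\lambda-1\|_{C^\alpha}<\e$,
$\gamma_\lambda=1$ outside $B$, and $\Lambda_{\gamma_\lambda}$ does not depend on
$\lambda$. Each $\gamma_\lambda$ has modulus of continuity $O(r^{1/2}\log(1/r))$.
\end{theorem}

\begin{remark}
Multiplying the family by $1+i\kappa$, with $\kappa>0$ and $\e$ small in terms of
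$\kappa$, gives examples in which conductivity and permittivity are both
positive.
\end{remark}

Theorem \ref{thmNU} is deduced from Theorem \ref{thmUC} in Section \ref{secNU}.

\subsection{Density of products}

\begin{theorem}\label{thmD}
Let $1/2<\alpha<1$, let $Q_1,Q_2$ be potentials and $m_+,m_-\in\cQ^\alpha$. Assume
that
\begin{equation}\label{orth}
\langle m_+,w^1_+w^2_-\rangle+\langle m_-,w^1_-w^2_+\rangle=0
\end{equation}
whenever $(D-Q_j)w^j=0$ in $\D_2$ for $j=1,2$. Then $m_+=m_-=0$.
\end{theorem}

The proof occupies Sections \ref{secprel} to \ref{secD}.

\subsection{Uniqueness above the exponent $1/2$}

\begin{theorem}\label{thmU}
Let $\Omega$ be a bounded Lipschitz domain, $1/2<\alpha<1$, and let
$\gamma_1,\gamma_2\in C^\alpha(\overline\Omega)$ be admittivities. If
$\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{theorem}

This is derived from Theorem \ref{thmD} in Section \ref{secU}.

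\section{Proofs}

\subsection{A solution with bounded support}\label{secUC}

We prove Theorem \ref{thmUC}. We solve \eqref{CB} on the cylinder
$\{\zeta=x+iy:\ x\in\R,\ y\in\R/2\pi\Z\}$, and then set $z=e^\zeta$.

\subsubsection{The ansatz}
Let $J$ be a large even integer. Constants will not depend on $J$ or on $j\ge J$.
Put
\[
k_j=\lfloor j^2\log^2j\rfloor,\qquad \ell_j=\frac1{j\log^2j},\qquad
x_j=-5\sum_{n\ge j}\ell_n .
\]
Thus $x_j$ increases to $0$, and
\begin{equation}\label{scales}
j/2\le k_j\ell_j\le j,\qquad 0<(k_{j+1}-k_j)\ell_j\le C .
\end{equation}
Inside $[x_j,x_{j+1}]$ we single out
\[
I_j=[x_j+\ell_j,x_j+2\ell_j],\qquad I_j'=[x_j+3\ell_j,x_j+4\ell_j].
\]
Let $\chi_j(x)$ be smooth, equal to $0$ left of $I_{j-1}$, to $1$ between $I_{j-1}$
and $I_j'$, and to $0$ right of $I_j'$, with $|\chi_j^{(n)}|\le C\ell_j^{-n}$ for
$n\le2$. For $j=J$ we take instead $\chi_J=1$ everywhere left of $I_J'$. The
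supports of $\chi_j$ and $\chi_{j+2}$ are disjoint. Set
\[
K_j=I_{j-1}'\cup I_j\quad(j>J),\qquad K_J=I_J .
\]
These sets are pairwise disjoint. On a component $I$ of $K_j$ we have $\chi_j=1$,
and exactly one other function $\chi_l$ is not identically zero. Namely, $l=j-1$
if $I=I'_{j-1}$, and $l=j+1$ if $I=I_j$. The letter $l$ keeps this meaning below.

Let $\zeta_j=x+i(-1)^jy$ and $P_j=\partial_x+i(-1)^j\partial_y$. Then $P_j=2\db$
for even $j$ and $P_j=2\partial$ for odd $j$. Also $P_j\zeta_j=0$ and
$P_{j\pm1}\zeta_j=2$. We look for a solution in the form
\begin{equation}\label{ansatz}
f=\sum_{j\ \rm even}\chi_jF_j,\qquad g=\sum_{j\ \rm odd}\chi_jF_j,\qquad
F_j=c_j\,e^{s_j}e^{-k_j\zeta_j},
\end{equation}
where $r_j:=P_js_j$ vanishes for $x\notin K_j$. The constants are fixed by $c_J=1$
and $c_{j+1}e^{-k_{j+1}x_j}=c_je^{-k_jx_j}$.

If $x<0$ lies in no $K_j$, then \eqref{CB} holds with $\nu=0$. Over a component $I$
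of $K_j$, whatever the parity of $j$, the system \eqref{CB} becomes
\[
P_l(\chi_lF_l)=\nu P_lF_j,\qquad P_jF_j=\nu P_j(\chi_lF_l).
\]
Since $P_lF_l=0$ there, the first equation gives
\begin{equation}\label{nu}
\nu=\frac{F_l}{F_j}\,\frac{\chi_l'}{P_ls_j-2k_j},
\end{equation}
and the second one is then
\begin{equation}\label{fixed}
r_j=\Bigl(\frac{F_l}{F_j}\Bigr)^2\chi_l'\;
\frac{\chi_l'+\chi_l\,(P_js_l-2k_l)}{P_ls_j-2k_j}.
\end{equation}
Moreover, over $I$,
\begin{equation}\label{ratio}
F_l/F_j=\rho(x)\,e^{s_l-s_j}\,e^{i(-1)^j(k_j+k_l)y},
\end{equation}
where $0<\rho\le C$ and $|\rho'|\le C/\ell_j$ by \eqref{scales}. The fast
oscillation in \eqref{ratio} is what allows us to solve \eqref{fixed}.

\subsubsection{Solving for the exponents}
For $a=\sum_{n\in\Z}a_n(x)e^{iny}$, with $a_n$ bounded and continuous on $\R$, let
$\|a\|=\sum_n\sup|a_n|$. This is a Banach algebra norm. Write
\[
\|\nabla a\|=\|\partial_xa\|+\|\partial_ya\|,\qquad
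\|a\|_{(j)}=\|a\|+k_j^{-1}\|\nabla a\| .
\]
If $a$ vanishes for $x\notin K_j$, define $s=T_ja$ as follows. With $m=(-1)^jn$,
its $n$-th Fourier coefficient is
\[
\int_{-\infty}^xe^{m(x-x')}a_n(x')\,dx'\quad(m\le0),\qquad
-\int_x^\infty e^{m(x-x')}a_n(x')\,dx'\quad(m>0).
\]
Then $P_js=a$, and this coefficient is bounded by
$\min(1/|n|,|K_j|)\sup|a_n|$. Hence $\|\partial_ys\|\le\|a\|$ and
$\|\partial_xs\|\le2\|a\|$. As $T_j$ commutes with derivatives,
\begin{equation}\label{T1}
\|\partial_xT_ja\|_{(j)}+\|\partial_yT_ja\|_{(j)}\le3\|a\|_{(j)}.
\end{equation}
Let $\mu$ be a nonzero integer. Treating separately the modes of $a$ with
$|n|\le|\mu|/2$ and with $|n|>|\mu|/2$, we also get
\begin{equation}\label{T2}
\|T_j(e^{i\mu y}a)\|\le\frac2{|\mu|}\bigl(\|a\|+|K_j|\,\|\partial_ya\|\bigr).
\end{equation}

Let $\mathcal X$ be the complex Banach space of sequences $r=(r_j)_{j\ge J}$ of
$C^1$ functions, with $r_j=0$ for $x\notin K_j$, such that
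\[
\|r\|_{\mathcal X}=\sup_j\bigl(\|T_jr_j\|+j^{1/2}k_j^{-1}\|r_j\|_{(j)}\bigr)<\infty .
\]
For $\|r\|_{\mathcal X}<1$ put $s_j=T_jr_j$. By \eqref{T1},
\begin{equation}\label{sj}
\|s_j\|\le1,\qquad
\|\partial_xs_j\|_{(j)}+\|\partial_ys_j\|_{(j)}\le3k_jj^{-1/2}.
\end{equation}
In particular, for $J$ large, $P_ls_j-2k_j$ has an inverse of norm at most $1/k_j$.
Let $\Phi(r)_j$ be the right-hand side of \eqref{fixed} over $K_j$, and $0$
elsewhere. By \eqref{ratio}, the contribution of a component $I$ has the form
$e^{i\mu y}R$ with $|\mu|=2(k_j+k_l)$. From \eqref{scales}, \eqref{sj} and the
algebra property,
\[
\|R\|\le C\ell_j^{-1},\qquad
\|\nabla R\|\le C\ell_j^{-1}\bigl(\ell_j^{-1}+k_jj^{-1/2}\bigr)
\le C\ell_j^{-1}k_jj^{-1/2}.
\]
Therefore $\|\Phi(r)_j\|_{(j)}\le C/\ell_j\le Ck_j/j$. Since $|K_j|\le C\ell_j$,
inequality \eqref{T2} gives $\|T_j\Phi(r)_j\|\le Cj^{-1/2}$. Thus
\[
\|\Phi(r)\|_{\mathcal X}\le CJ^{-1/2}\qquad\mbox{for }\|r\|_{\mathcal X}<1 .
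\]
The map $\Phi$ is bounded and its components are holomorphic in $r$. By Cauchy's
estimates it is, for $J$ large, a contraction of the closed ball of radius $1/2$
into itself. Its fixed point solves \eqref{fixed}. With $\nu$ defined by \eqref{nu}
over the $K_j$, and $\nu=0$ elsewhere, \eqref{CB} holds for $x<0$.

\subsubsection{End of the proof of Theorem \ref{thmUC}}
Each $s_j$ is $C^2$, and is holomorphic or antiholomorphic for $x\notin K_j$. Near a
component of $K_j$ the function $s_l$ is therefore smooth, and \eqref{fixed} has the
form $P_js_j=\Psi(\zeta,s_j,P_ls_j)$. Here $\Psi$ is smooth, and holomorphic in its
last argument with derivative at most $C/j<1$ along the solution. This equation is
elliptic, so $s_j$ is smooth \cite{Mo}. Hence $\nu$ is smooth for $x<0$.

By \eqref{nu}, \eqref{ratio} and \eqref{sj}, the part $\nu_j$ of $\nu$ carried by
$K_j$ satisfies $|\nu_j|\le C/j$ and $|\nabla\nu_j|\le Ck_j/j$. The $\nu_j$ have
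disjoint supports, so
\[
|\nu(\zeta)-\nu(\zeta')|\le C\sup_{j\ge J}\,j^{-1}\min(1,k_j|\zeta-\zeta'|).
\]
As $k_j\le j^2\log^2j$, the modulus of continuity of $\nu$ is $O(r^{1/2}\log(1/r))$.
Moreover $\|\nu\|_{C^\alpha}\le C\sup_{j\ge J}k_j^\alpha/j$, which tends to $0$ as
$J\to\infty$ because $\alpha<1/2$.

Put $M_j=c_je^{-k_jx_j}$. Then $M_{j+1}=M_je^{-5k_{j+1}\ell_j}\le M_je^{-j}$. For
$x_j\le x\le x_{j+1}$, the functions $f,g$ and their gradients are bounded by
$Ck_jM_j$, which tends to $0$. So $f$ and $g$, extended by $0$ to $x\ge0$, are $C^1$
and solve \eqref{CB} on the whole cylinder.

Pass to the variable $z=e^\zeta$, and set
\[
\gamma=\frac{1-\nu}{1+\nu},\qquad p=\frac{f+g}2,\qquad p^*=\frac{f-g}{2i}.
\]
For $J$ large, $\nu$ is supported in $e^{-1}\le|z|\le1$, and $(a)$, $(b)$ follow.
For $x<x_J$ we have $g=0$ and $f=z^{-k_J}e^{s_J}$, with $s_J$ bounded and
holomorphic. This gives $(c)$. Between $I_J$ and $I_J'$ we have $\nu=0$, $f=F_J$ and
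$g=F_{J+1}$, which gives $(d)$. \qed

\subsection{Invisible deformations}\label{secNU}

We prove Theorem \ref{thmNU}. After a similarity, which changes H\"older norms by a
fixed factor, we may assume that $B=\overline\D$. Let $\gamma,p,p^*,k$ be as in
Theorem \ref{thmUC}.

\begin{lemma}\label{lemh}
There is a solution $(h,h^*)$ of \eqref{conj} in $\D_2$ such that $h$ and $h^*$
vanish to order at least $k+1$ at $0$, and $hp^*-ph^*\not\equiv0$.
\end{lemma}

\begin{proof}
For a harmonic polynomial $P$, let $h_P\in P+H^1_0(\D_2)$ solve \eqref{div}. Since
$\gamma=1$ outside $\D$, the energy estimate gives
\[
\|\nabla(h_P-P)\|_{L^2(\D_2)}\le\frac{\e}{1-\e}\|\nabla P\|_{L^2(\D)}.
\]
As $\e<1/2$, $h_P$ is nonconstant on $\D$ whenever $P$ is nonconstant. Near $0$ the
function $h_P$ is harmonic, so vanishing to order $k+1$ amounts to finitely many
linear conditions on $P$. Choose a nonconstant $P$ satisfying them. Put $h=h_P$, and
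normalize $h^*(0)=0$.

Suppose that $hp^*=ph^*$. On the annulus in $(d)$ we then have
\[
\frac{h+ih^*}{p+ip^*}=\frac{h-ih^*}{p-ip^*}.
\]
The left side is holomorphic and the right side is antiholomorphic. Both are
therefore equal to a constant $\kappa$, and $h=\kappa p$ on the annulus. Since
$\gamma$ is smooth in $\D$, this identity extends to $\D\setminus\{0\}$. The pole of
$p$ forces $\kappa=0$, whence $h=0$ in $\D$, a contradiction.
\end{proof}

If $u_1,u_2$ are solutions with conjugates $u_1^*,u_2^*$, the form
\[
\cW(u_1,u_2)=u_1\,du_2^*-u_2\,du_1^*
\]
is closed by \eqref{conj}. If one of the two solutions is $p$, this form vanishes
outside $\D$. It then has no period around $0$, and is exact on the punctured disk.

Replace $(h,h^*)$ by $(\lambda h,\lambda h^*)$, with $\lambda\in\C$ small. Define
$\omega$ and $\phi$ by
\[
d\omega=\cW(p,h),\qquad \omega=1\ \mbox{ outside }\D,\qquad
\phi=1+\frac{hp^*-ph^*}{\omega}.
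\]
The orders of $p$ and $h$ at $0$ show that $\omega=1+\lambda\omega_1$ and
$\phi=1+\lambda\phi_1/(1+\lambda\omega_1)$. Here $\omega_1$ and $\phi_1\not\equiv0$
are Lipschitz, vanish outside $\D$, and do not depend on $\lambda$. For $\lambda$ in
a small disk, the functions
\[
\gamma_\lambda=\gamma\phi^2
\]
are therefore pairwise distinct, and have the required support, size and modulus of
continuity. It remains to prove that $\Lambda_{\gamma_\lambda}=\Lambda_\gamma$.

Let $u\in H^1(\Omega)$ solve \eqref{div}. Fix $R\in(1,2)$ with $\D_R\subset\Omega$,
and a conjugate $u^*$ in $\D_R$. Define $a$ and $b$ in $\D_R\setminus\{0\}$ by
\[
d(\omega a)=\cW(h,u),\quad a(0)=0,\qquad\quad
d(\omega b)=\cW(u,p),\quad b=0\ \mbox{ outside }\D .
\]
Put
\[
U=u+ap+bh,\qquad V=u^*+ap^*+bh^*,\qquad \eta=du^*+a\,dp^*+b\,dh^* .
\]
Near $0$ we have $a=O(|z|^{k+1})$, $da=O(|z|^k)$, $b=O(|z|^{-k})$ and
$db=O(|z|^{-k-1})$. Thus $U$ and $V$ are Lipschitz near $0$, and $C^1$ elsewhere in
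$\D_R$. Outside $\D$, we have $U=u$.

Expanding the definitions, we find
\begin{align*}
\omega\,da&=\cW(h,u)-a\,\cW(p,h)=h\eta-U\,dh^*,\\
\omega\,db&=\cW(u,p)-b\,\cW(p,h)=U\,dp^*-p\eta .
\end{align*}
Hence $p\,da+h\,db=-U\,d\omega/\omega$, and $p^*da+h^*db=(\phi-1)\eta-U\eta_0$ with
$\eta_0=(p^*dh^*-h^*dp^*)/\omega$. Consequently
\begin{equation}\label{mout}
\gamma*dU=\eta-U\,\frac{\gamma*d\omega}{\omega},\qquad dV=\phi\eta-U\eta_0 .
\end{equation}
In the special case $u=1$, $u^*=0$, we have $a=-h^*/\omega$, $b=p^*/\omega$, $U=\phi$
and $\eta=\eta_0$. The first identity in \eqref{mout} then gives
$\gamma*d\phi=\eta_0-\phi\,\gamma*d\omega/\omega$. For general $u$ it follows that
\[
\gamma\phi^2*d(U/\phi)=\gamma\,(\phi*dU-U*d\phi)=\phi\eta-U\eta_0=dV .
\]
So $U/\phi$ solves $\dv(\gamma_\lambda\nabla(U/\phi))=0$ in $\D_R$, the origin
included. Extended by $u$, it is a solution in $\Omega$ which equals $u$ outside $\D$.
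There $\gamma_\lambda=\gamma$, so the two solutions have the same trace and the same
conormal derivative on $\partial\Omega$. As $u$ was arbitrary,
$\Lambda_{\gamma_\lambda}=\Lambda_\gamma$. Rescaling $\lambda$ completes the proof.
\qed

\subsection{Preliminaries on Dirac systems}\label{secprel}

From now on $1/2<\beta<\alpha<1$. For a disk $B$, let $\cS_Q(B)$ be the space of
solutions of $(D-Q)w=0$ in $B$ which belong to $L^2(B)$. In the next lemma, proved in
the Appendix, there is no condition on the support of $Q$.

\begin{lemma}\label{local}
There is a bounded operator $\Pi:L^2(\D_4)^2\to C^\beta(\D)^2$, acting on each
component separately, with the following property. If $q_\pm=\dv\Theta_\pm$ with
$[\Theta_\pm]_\alpha\le\eta$, and $\eta\ge0$ is small enough, then
\[
\|w-\Pi w\|_{C^\beta(\D)}\le C\eta\,\|w\|_{L^2(\D_4)},\qquad w\in\cS_Q(\D_4).
\]
\end{lemma}

After a dilation, the lemma applies to any potential on disks of radius $1/t$, with
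$\eta=Ct^{-\alpha}$ and $t$ large. Thus $\cS_Q(B)$ is closed in $L^2(B)^2$, and
convergence in this space implies convergence in $C^\beta_{loc}(B)$.

We now double the variables. Let $z=(z_1,z_2)\in\C^2$, and consider functions
$W=(W_\sigma)$ indexed by $\sigma=(\sigma_1,\sigma_2)\in\{+,-\}^2$. We call $\sigma$
\emph{pure} if $\sigma_1=\sigma_2$, and \emph{mixed} otherwise. Given two potentials,
we let $D_j$ and $Q_j$ act on the variable $z_j$ and the index $\sigma_j$. Operators
with different $j$ commute, and each $Q_j$ exchanges pure and mixed components. A
\emph{bisolution} is a function $W\in H^{1/2}_{loc}(\C^2)$ with $(D_j-Q_j)W=0$ for
$j=1,2$. We call $W^0$ \emph{free} if $D_1W^0=D_2W^0=0$. Constants may depend on
$Q_1,Q_2$, but not on the large parameter $t$.

\begin{lemma}\label{tensor}
Let $W$ be a bisolution and $B\subset\C$ a disk.
\begin{itemize}
\item[$1.$] $W$ is the limit in $C^\beta_{loc}(B\times B)$ of finite sums of functions
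$w^1(z_1)\otimes w^2(z_2)$, with $w^j\in\cS_{Q_j}(B)$.
\item[$2.$] Assume that $B$ has radius $1/t$ and that $W^0$ is free. For each $\sigma$,
the function $E=W_\sigma-W^0_\sigma$ satisfies, on $B\times B$,
\[
\|E\|_\infty+t^{-\beta}[E]_\beta\le
Ct^2\bigl(\|E\|_{L^2(4B\times4B)}+t^{-\alpha}\|W\|_{L^2(4B\times4B)}\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Integrating $W$ against a test function in one variable yields a solution in the
other. Hence $W$ belongs to the Hilbert tensor products $\cS_{Q_1}(B)\otimes L^2$ and
$L^2\otimes\cS_{Q_2}(B)$, and so to $\cS_{Q_1}(B)\otimes\cS_{Q_2}(B)$.

A bounded operator $A$ from a Hilbert space into $C^\beta$ is the same as a $C^\beta$
family of linear functionals on that space. For two such operators, $A_1\otimes A_2$
therefore maps the Hilbert tensor product into the $C^\beta$ functions of $(z_1,z_2)$,
with norm at most $C\|A_1\|\|A_2\|$. Applied to restriction operators, this proves~1.

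For 2, dilate $B$ to $\D$, which multiplies $L^2$ norms on $\C^2$ by $t^2$. On
$\cS_{Q_j}(\D_4)$, restriction to $\D$ differs from $\Pi$ by an operator of norm at most
$Ct^{-\alpha}$. Hence
\[
\|W-(\Pi\otimes\Pi)W\|_{C^\beta}\le Ct^{-\alpha}\|W\|_{L^2},
\]
and likewise $W^0=(\Pi\otimes\Pi)W^0$. Since $\Pi\otimes\Pi$ acts on each component
separately, 2 follows.
\end{proof}

\subsection{Weighted estimates in two variables}

Each $\sigma$ defines a complex structure on $\C^2$, whose Cauchy--Riemann operators
are $\partial^{\sigma_1}_{z_1}$ and $\partial^{\sigma_2}_{z_2}$. The corresponding Levi
form is
\[
\cL_\sigma\varphi(\xi)=\sum_{j,n}\partial_{z_j}^{-\sigma_j}\partial_{z_n}^{\sigma_n}
\varphi\;\xi_j\overline{\xi_n}.
\]
The diagonal is a complex line for pure $\sigma$, and is totally real for mixed
$\sigma$. So a weight which stays bounded on the diagonal can have a large Levi form in
the mixed case. This will be enough, because the potentials only couple pure components
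to mixed ones. Put
\[
\delta=|z_1-z_2|\,(1+|z_1-z_2|^2)^{-1/2}.
\]

\begin{lemma}\label{weight}
For $t\ge1$ there is a smooth real function $\varphi$ on $\C^2$ such that:
\begin{itemize}
\item[$(a)$] $\cL_\sigma\varphi(\xi)\ge ct^2|\xi|^2$ for mixed $\sigma$;
\item[$(b)$] $\cL_\sigma\varphi(\xi)\ge|\xi|^2+ct^2(|\xi_1-\xi_2|^2+\delta^2|\xi|^2)$
for pure $\sigma$;
\item[$(c)$] $\varphi\ge ct^2|z_1-z_2|^2$ on $\C^2$, and
$\varphi\le C(1+t^2|z_1-z_2|^2)$ on $\D_2\times\D_2$;
\item[$(d)$] $|\nabla_{z_j}\varphi|\le C(1+t^2\delta)$ when $|z_j|\le2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Xi$ be smooth and convex, with $\Xi=0$ on $(-\infty,100]$ and $\Xi'=1$ on
$[101,\infty)$. Let $\chi\ge0$ be a test function equal to $1$ for $|z|^2\le102$. For a
small fixed $\e>0$, put $\varphi=|z|^2+t^2\psi$, where
\[
\psi=\Xi(|z|^2)+\e\chi\,\bigl(|z_1-z_2|^2+\e|z_1^2-z_2^2|^2\bigr).
\]
The first term is convex. For $|z|^2\ge101$ we have
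$\cL_\sigma\psi\ge(1-C\e)|\xi|^2$ for all $\sigma$. Let now $|z|^2<102$. For mixed
$\sigma$ the function $\operatorname{Re}(z_1\overline{z_2})$ is pluriharmonic, so
$\cL_\sigma\psi\ge\e(1-C\e)|\xi|^2$. For $\sigma=(+,+)$,
\[
\cL_\sigma\psi\ge\e|\xi_1-\xi_2|^2+4\e^2|z_1\xi_1-z_2\xi_2|^2 ,
\]
and $z_1\xi_1-z_2\xi_2=(z_1-z_2)\xi_1+z_2(\xi_1-\xi_2)$. The case $(-,-)$ follows by
conjugation. This proves $(a)$ and $(b)$, and $(c)$ is clear.

As to $(d)$, the term containing $\chi$ has gradient $O(\delta)$. For $|z_j|\le2$, the
$z_j$-gradient of $\Xi(|z|^2)$ is bounded. It vanishes unless $|z|\ge10$, in which case
$\delta\ge1/2$.
\end{proof}

Define
\[
b_\sigma=t^2\quad(\sigma\mbox{ mixed}),\qquad
b_\sigma=N+t^2\delta^2\quad(\sigma\mbox{ pure}).
\]
In the pure case $\log b_\sigma$ depends only on $z_1-z_2$, and
$|\nabla\log b_\sigma|^2+|\nabla^2\log b_\sigma|\le Ct^2/N$. By $(b)$ we can fix $N\ge1$,
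independent of $t$, so that for every $\sigma$
\begin{equation}\label{logb}
|\cL_\sigma(\log b_\sigma)(\xi)|+
\Bigl|\sum_j\overline{\xi_j}\,\partial^{\sigma_j}_{z_j}\log b_\sigma\Bigr|^2
\le\frac14\cL_\sigma\varphi(\xi),\qquad
\cL_\sigma\varphi(\xi)\ge c\,b_\sigma|\xi|^2 .
\end{equation}
For fixed $t$, each $b_\sigma$ is bounded above and below.

Let $L=L^2(\C^2,e^{-2\varphi})$, and let $Y_\sigma\subset L$ be the Hilbert space with
norm
\[
\|F\|_{Y_\sigma}^2=\|b_\sigma^{1/2}F\|_L^2+\sum_j\|\partial_{z_j}^{\sigma_j}F\|_L^2 .
\]
Test functions are dense in $Y_\sigma$, and $Y_\sigma\subset H^1_{loc}$. Put
$X_\sigma=[L,Y_\sigma]_{1/2}$, and let $X_\sigma'$ be its antidual for the scalar product
of $L$. By interpolation, $X_\sigma\subset H^{1/2}_{loc}$ and
\begin{equation}\label{bX}
\|b_\sigma^{1/4}F\|_L\le\|F\|_{X_\sigma}\le\|F\|_L^{1/2}\|F\|_{Y_\sigma}^{1/2}.
\end{equation}
We use the same symbols for pairs of functions. The Dolbeault complex of the structure
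$\sigma$ consists of the operators
\[
d_0F=(\partial^{\sigma_1}_{z_1}F,\ \partial^{\sigma_2}_{z_2}F),\qquad
d_1(F_1,F_2)=\partial^{\sigma_1}_{z_1}F_2-\partial^{\sigma_2}_{z_2}F_1,
\]
taken with their maximal domains in $L$.

We need two standard facts from $L^2$ theory, see \cite{Ho} and \cite[Ch.~VIII]{De}.
The first is the Kohn--Morrey--H\"ormander inequality. In view of \eqref{logb}, it gives
\begin{equation}\label{KMH}
\|F\|_{Y_\sigma}\le C(\|d_0^*F\|_L+\|d_1F\|_L),\qquad
\|G\|_{Y_\sigma}\le C\|d_1^*G\|_L
\end{equation}
on the domains of the operators involved. The second is H\"ormander's estimate. If $\Phi$
is smooth, $\cL_\sigma\Phi\ge c|\xi|^2$, and $V\in L^2(e^{-\Phi})$ is orthogonal to the
$\sigma$-holomorphic functions of that space, then
\begin{equation}\label{Hor}
\int|V|^2e^{-\Phi}\le\int|d_0V|_\Phi^2\,e^{-\Phi},\qquad
|F|^2_\Phi:=\sup_{\xi\ne0}
\frac{|F_1\overline{\xi_1}+F_2\overline{\xi_2}|^2}{\cL_\sigma\Phi(\xi)} .
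\end{equation}

By \eqref{KMH}, the range of $d_0$ is $\ker d_1$, and $d_1$ is onto. Let $P$ be the
orthogonal projection onto $\ker d_1$. Let $S_0F$ be the solution of least norm of
$d_0V=PF$, and $S_1G$ that of $d_1F=G$. On the domain of $d_1$ we have
\begin{equation}\label{homot}
d_0S_0+S_1d_1=I .
\end{equation}

\begin{lemma}\label{lemS}
The operators $S_0$ and $S_1$ are bounded from $L$ to $Y_\sigma$, and extend boundedly
from $X_\sigma'$ to $X_\sigma$. The bounds do not depend on $t$.
\end{lemma}

\begin{proof}
By duality and interpolation, it suffices to bound $S_0,S_1,S_0^*,S_1^*$ from $L$ to
$Y_\sigma$. The operators $d_1S_1$, $d_0^*S_0^*$ and $d_1^*S_1^*$ are orthogonal
projections, while $d_0^*S_1=0$ and $d_1S_0^*=0$. So \eqref{KMH} settles all cases but
that of $S_0$.

For $S_0$ we use an argument of Berndtsson and Charpentier \cite{BC}. Let $V=S_0F$,
$b=b_\sigma$ and $\Phi=2\varphi+\log b$. The function $bV$ is orthogonal to the
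$\sigma$-holomorphic functions in $L^2(e^{-\Phi})$, and
$\cL_\sigma\Phi\ge\cL_\sigma\varphi$. By \eqref{Hor} and \eqref{logb},
\[
\|b^{1/2}V\|_L^2\le\int b\,|d_0V+V\,d_0\log b|_\varphi^2\,e^{-2\varphi}
\le C\|d_0V\|_L^2+\frac12\|b^{1/2}V\|_L^2 .
\]
As $\|d_0V\|_L\le\|F\|_L$, the lemma follows.
\end{proof}

Let $X$, $X'$ and $Y$ be the direct sums over $\sigma$ of $X_\sigma$, $X_\sigma'$ and
$Y_\sigma$.

\begin{lemma}\label{lemQ}
For $j=1,2$, the norm of $Q_j:X\to X'$ is at most
$Ct^{1/2-\alpha}\max_\pm[\Theta_\pm]_\alpha$, where $\dv\Theta_\pm$ are the entries of
$Q_j$.
\end{lemma}

\begin{proof}
Take $j=1$, and put $\tau=t(N+t^2\delta^2)^{1/2}$. If $\sigma$ is pure and $\sigma'$ is
mixed, then $b_\sigma b_{\sigma'}=\tau^2$. Moreover $\tau\ge t$ and
$|\nabla\log\tau|\le Ct$. Let $\tau_n=2^nt$ for $n\ge0$. We can choose smooth real
functions $\eta_n$, supported where $|z_1|\le2$ and $\tau_n/2\le\tau\le2\tau_n$, with
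$|\eta_n|\le1$, $|\nabla\eta_n|\le Ct$, and $\sum\eta_n^2=1$ for $|z_1|\le1$. On the
support of $\eta_n$, each $b_\sigma$ is comparable to a constant
$b_{\sigma,n}\le\tau_n^2$, and $|\nabla_{z_1}\varphi|\le C\tau_n$ by Lemma \ref{weight}.

Write $\|\cdot\|_{s,n}$ for the norm of $L^2$ in $z_2$ with values in $H^s_{\tau_n}$ in
$z_1$. Let $A_nF=\eta_ne^{-\varphi}F$. In the plane $\|\nabla a\|_{L^2}$ equals
$2\|\partial^\pm a\|_{L^2}$. Hence, for every $\sigma$,
\[
\|A_nF\|_{0,n}\le\|F\|_L,\qquad
\|A_nF\|_{1,n}\le C\tau_nb_{\sigma,n}^{-1/2}\|F\|_{Y_\sigma}.
\]
By interpolation,
$\|A_nF\|_{1/2,n}\le C\tau_n^{1/2}b_{\sigma,n}^{-1/4}\|F\|_{X_\sigma}$.

Let $q=\dv\Theta$ be an entry of $Q_1$, and let one of $\sigma,\sigma'$ be pure and the
other mixed. Applying \eqref{q2} for each $z_2$, we get for test functions $F,G$
\begin{align*}
|\langle qF,\overline Ge^{-2\varphi}\rangle|
&\le\sum_n|\langle qA_nF,\overline{A_nG}\rangle|\\
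&\le C[\Theta]_\alpha\sum_n\tau_n^{1-\alpha}(b_{\sigma,n}b_{\sigma',n})^{-1/4}
\|F\|_{X_\sigma}\|G\|_{X_{\sigma'}} .
\end{align*}
The numerical series is at most $C\sum_n\tau_n^{1/2-\alpha}\le Ct^{1/2-\alpha}$, because
$\alpha>1/2$.
\end{proof}

\begin{proposition}\label{bisol}
For $t$ large and every free $W^0\in Y$, there is a bisolution $W\in X$ with
$\|W-W^0\|_X\le Ct^{1/2-\alpha}\|W^0\|_X$.
\end{proposition}

\begin{proof}
Let $d_0,d_1,S_0,S_1$ act on each component $\sigma$ with its own complex structure. Thus
$d_0W=(D_1W,D_2W)$. By Lemmas \ref{lemS} and \ref{lemQ}, the equation
\begin{equation}\label{LS}
W=W^0+S_0(Q_1W,Q_2W)
\end{equation}
has a unique solution in $X$, and this solution obeys the stated bound. We must show that
$E_j=(D_j-Q_j)W$ vanishes for $j=1,2$.

Assume first that the potentials are smooth. Then $Q_jW\in L$, so $W\in Y$ and $E_j\in L$.
As operators with different indices commute,
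\[
d_1(Q_1W,Q_2W)=Q_2D_1W-Q_1D_2W=Q_2E_1-Q_1E_2\in L .
\]
Applying $d_0$ to \eqref{LS} and using \eqref{homot}, we obtain
\[
(E_1,E_2)=S_1(Q_1E_2-Q_2E_1).
\]
Hence $E=(E_1,E_2)$ lies in $X$, and $\|E\|_X\le Ct^{1/2-\alpha}\|E\|_X$. So $E=0$ for $t$
large. How large depends only on the seminorms $[\Theta]_\alpha$.

In general, mollify the fields $\Theta$. Their seminorms do not increase, and they converge
in $C^\beta$. By Lemma \ref{lemQ} with $\beta$ in place of $\alpha$, the mollified
potentials converge as operators from $X$ to $X'$. The solutions of \eqref{LS} then converge
in $X$, hence in $H^{1/2}_{loc}$, and the equations pass to the limit.
\end{proof}

\subsection{Proof of the density result}\label{secD}

We prove Theorem \ref{thmD}. Write $\operatorname{tr}F(z)=F(z,z)$. By \eqref{orth} and
Lemma \ref{tensor}, every bisolution satisfies
\begin{equation}\label{orth2}
\langle m_+,\operatorname{tr}W_{+-}\rangle+\langle m_-,\operatorname{tr}W_{-+}\rangle=0 .
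\end{equation}
Let $g\in L^2(\C)$ have norm $1$ and Fourier transform supported in $|\xi|\le t$. Define a
free $W^0$ whose only nonzero component is
\[
W^0_{+-}(z_1,z_2)=\frac1{2\pi}\int_{|\xi|\le t}\widehat g(\xi)\,
e^{i(\overline\xi z_1+\xi\overline{z_2})/2}\,d\xi ,
\]
where $d\xi$ is area measure. Its trace is $g$. For fixed $\zeta=z_1-z_2$, its $L^2$ norm in
$z_1$ is at most $e^{t|\zeta|/2}$ by Plancherel's theorem. By Lemma \ref{weight}$(c)$,
\[
\|W^0\|_L^2\le\int_\C e^{t|\zeta|-2ct^2|\zeta|^2}\,d\zeta=Ct^{-2}.
\]
Since $\|W^0\|_Y=t\|W^0\|_L$, we get $\|W^0\|_X\le Ct^{-1/2}$ from \eqref{bX}. Let $W$ be
given by Proposition \ref{bisol}. Using \eqref{bX} again, we find for mixed $\sigma$
\begin{equation}\label{err}
\|W_\sigma-W^0_\sigma\|_L+t^{-\alpha}\|W\|_L\le Ct^{-1/2-\alpha}.
\end{equation}

Cover $\overline\D$ by disks $B_n$ of radius $1/t$, such that the disks $4B_n$ lie in $\D_2$
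and have bounded overlap. Take test functions $\rho_n$ on $B_n$ with $0\le\rho_n\le1$,
$|\nabla\rho_n|\le Ct$, and $\rho=\sum\rho_n=1$ on $\overline\D$. Let $\sigma$ be mixed, put
$e_\sigma=\operatorname{tr}(W_\sigma-W^0_\sigma)$, and let $a_n$ be the right-hand side of
the inequality in Lemma \ref{tensor} for $B=B_n$. Since $\beta>1/2$, a dilation shows that
$\|\rho_ne_\sigma\|_{H_t^{1/2}}\le Ct^{-1/2}a_n$.

For functions $f_n$ supported in $B_n$ one has
$\|\sum f_n\|^2_{H^{1/2}_t}\le C\sum\|f_n\|^2_{H^{1/2}_t}$. Indeed, let $\widetilde\rho_n$ be
a cutoff at scale $1/t$, equal to $1$ on $B_n$ and supported in $2B_n$. The map
$(f_n)\mapsto\sum\widetilde\rho_nf_n$ is bounded from $\ell^2(H^s_t)$ to $H^s_t$ for $s=0$
and $s=1$, hence for $s=1/2$. As $\varphi\le C$ on $4B_n\times4B_n$, we deduce from
\eqref{err} that
\[
\|\rho e_\sigma\|_{H^{1/2}_t}\le Ct^{-1/2}\,t^2\,t^{-1/2-\alpha}=Ct^{1-\alpha}.
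\]
Write $m=(m_+,m_-)$. Identity \eqref{orth2} now gives
\begin{equation}\label{low}
|\langle m_+,g\rangle|\le Ct^{1-\alpha}\|m\|_{H^{-1/2}_t}.
\end{equation}
Exchanging $z_1$ and $z_2$ in the formula for $W^0_{+-}$, and placing the result in the
component $(-,+)$, we get the same bound for $m_-$.

Let $M(t)$ be the $L^2$ norm of $\widehat m$ on $\{|\xi|\le t\}$. Take the supremum over $g$
in \eqref{low}, and split the right-hand side dyadically. For all large $t$,
\[
M(t)\le Ct^{1/2-\alpha}\sum_{j\ge0}2^{-j/2}M(2^jt).
\]
Fix $s$ with $1-\alpha<s<1/2$. Since $m\in H^{-s}$, the quantity
$M^*(T)=\sup_{t\ge T}t^{-s}M(t)$ is finite. The last inequality yields
$M^*(T)\le CT^{1/2-\alpha}M^*(T)$. Thus $M^*(T)=0$ for $T$ large, and $m=0$. \qed

\subsection{Proof of the uniqueness result}\label{secU}

We prove Theorem \ref{thmU}. We first check that $\gamma_1=\gamma_2$ on $\partial\Omega$, by
the method of singular solutions \cite{Al}. The forms $\Lambda_{\gamma_j}$ are symmetric and
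equal. Hence, if $u_j$ solves the equation with coefficient $\gamma_j$,
\begin{equation}\label{Ales}
\int_\Omega(\gamma_1-\gamma_2)\nabla u_1\cdot\nabla u_2=0 .
\end{equation}
Let $z_0\in\partial\Omega$, and let $a_n\notin\overline\Omega$ tend to $z_0$. Put
$h_n=\kappa_n/(z-a_n)$, with $\kappa_n>0$ such that $\|\nabla h_n\|_{L^2(\Omega)}=1$. By the
interior cone condition $\kappa_n\to0$, so $|\nabla h_n|^2$ concentrates at $z_0$. Let $u_1$
and $u_2$ have traces $h_n$ and $\overline{h_n}$. Since $h_n$ is harmonic,
\[
\|\nabla(u_1-h_n)\|_{L^2}\le C\|(\gamma_1-\gamma_1(z_0))\nabla h_n\|_{L^2}\to0,
\]
and similarly for $u_2-\overline{h_n}$. In the limit, \eqref{Ales} gives
$\gamma_1(z_0)=\gamma_2(z_0)$.

We may assume that $\overline\Omega\subset\D$. Let $\theta_j=\frac12\log\gamma_j$, with the
principal branch. Extend $\theta_1$ to a $C^\alpha$ function with compact support in $\D$, and
put $\theta_2=\theta_1$ outside $\Omega$. Then $\theta_2\in C^\alpha$ as well. Extend
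$\gamma_j$ as $e^{2\theta_j}$, and let $Q_j$ be the potential $(\db\theta_j,\partial\theta_j)$.
The transpose of $D-Q_2$ is $-(D-Q_2')$, where $Q_2'=(-\partial\theta_2,-\db\theta_2)$.

Let $(D-Q_1)w^1=0$ and $(D-Q_2')w^2=0$ in $\D_2$. By Proposition \ref{link}, $w^1$ comes from
a conjugate pair $(u,v)$ for $\gamma_1$. Inside $\Omega$, replace $u$ by the
$\gamma_2$-solution with the same trace. Since $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, the
resulting function $\widetilde u$ solves $\dv(\gamma_2\nabla\widetilde u)=0$ in $\D_2$. It has
a conjugate which equals $v$ outside $\D$. We thus obtain a solution $\widetilde w$ of
$(D-Q_2)\widetilde w=0$ such that $\widetilde w-w^1$ has compact support in $\D_2$. Therefore
\[
0=\langle(D-Q_2)(\widetilde w-w^1),w^2\rangle=\langle(Q_2-Q_1)w^1,w^2\rangle .
\]
This is \eqref{orth} for the potentials $Q_1$ and $Q_2'$, with
$m_+=\partial(\theta_2-\theta_1)$ and $m_-=\db(\theta_2-\theta_1)$. By Theorem \ref{thmD},
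$\theta_2-\theta_1$ is constant. Having compact support, it vanishes. \qed

\section{Conclusion}

For complex coefficients in the plane, the critical H\"older exponent in Calder\'on's problem
is $1/2$. The class $C^{1/2}$ itself is left open: our examples miss it by a logarithm, and
the estimates \eqref{q2} and Lemma \ref{lemQ} require $\alpha>1/2$. We also do not know whether
a nonconstant bounded admittivity can have the same boundary measurements as a constant one.
The deformation of Section \ref{secNU} does not produce such an example, since it starts from
an equation without unique continuation.

\appendix
\section{Appendix. Proof of technical results}

Let $\cT$ be the convolution with $1/(\pi z)$ on the first component and with
$1/(\pi\overline z)$ on the second. Then $\cT DF=F$ for compactly supported $F$. Fix a test
function $\chi_0$ equal to $1$ on $\D_4$, and put $\cT_0=\chi_0\cT\chi_0$. By Calder\'on--Zygmund
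theory, $\cT_0$ maps $H^{s-1,r}$ boundedly into $H^{s,r}$ for $0\le s\le1$ and $1<r<\infty$.

\medskip

\noindent{\it Proof of Lemma \ref{local}.} Fix $s$ with $\beta<s<\alpha$. For a test function
$\chi$ on $\D_4$, the commutator $[D,\chi]$ is a diagonal multiplication operator, and
\begin{equation}\label{loc}
\chi w=\cT_0Q(\chi w)+\cT_0[D,\chi]w .
\end{equation}
By \eqref{q1}, $\cT_0Q$ has norm at most $C\eta$ on $H^{1/2}$, and at most $C_r\eta$ on
$H^{s,r}$. For $\eta$ small, the same Neumann series inverts $I-\cT_0Q$ on both spaces. So
\[
\|\chi w\|_{H^{s,r}}\le C\|[D,\chi]w\|_{H^{s-1,r}}
\]
whenever the right-hand side is finite.

We use this twice. First take $r=2/s$ and $\chi=1$ on $\D_3$. Since $L^2\subset H^{s-1,2/s}$, the
Sobolev embedding gives $\|w\|_{L^r(\D_3)}\le C_r\|w\|_{L^2(\D_4)}$ for all $r<\infty$. Next fix
$r$ with $s-2/r>\beta$, and take $\chi$ supported in $\D_3$ and equal to $1$ on $\D_2$. We get
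$\|\chi w\|_{H^{s,r}}\le C\|w\|_{L^2(\D_4)}$.

With this second $\chi$, let $\Pi w$ be the restriction of $\cT_0[D,\chi]w$ to $\D$. The operator
$\Pi$ is diagonal and has a smooth kernel. By \eqref{loc}, $w-\Pi w=\cT_0Q(\chi w)$ on $\D$. The
norm of the right-hand side in $H^{s,r}\subset C^\beta$ is at most $C\eta\|w\|_{L^2(\D_4)}$. \qed

\medskip

\noindent{\it Proof of Proposition \ref{link}.} By \eqref{mult}, formula \eqref{subst} is a
bijection on pairs of $H^{1/2}_{loc}$ functions. For smooth $\theta,u,v$, Leibniz's rule gives
\[
\partial^\pm w_\pm-(\partial^\pm\theta)\,w_\mp
=e^\theta\partial^\pm u\pm ie^{-\theta}\partial^\pm v .
\]
By \eqref{mult} and \eqref{q1}, both sides depend continuously in $H^{-1/2}_{loc}$ on
$\theta\in C^\beta$ and $u,v\in H^{1/2}_{loc}$. So the identity holds in general, and $(D-Q)w=0$
is equivalent to \eqref{conj}.

It remains to see that $H^{1/2}_{loc}$ solutions of \eqref{conj} are in $H^1$ near any point
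$z_0$. Replace $u$ by $\gamma(z_0)u$ and $\gamma$ by $\gamma/\gamma(z_0)$, and dilate a small disk
about $z_0$ to $\D_4$. Then $F=(u+iv,u-iv)$ solves \eqref{CB} in $\D_4$, with a coefficient $\nu$
which extends to $\C$ with arbitrarily small $C^\alpha$ norm. Write $D'(f,g)=(\db g,\partial f)$.
For a test function $\chi$ on $\D_4$,
\[
\chi F=\cT_0\,\nu D'(\chi F)+\cT_0\bigl([D,\chi]-\nu[D',\chi]\bigr)F .
\]
The last term lies in $H^1$. The operator $\cT_0\,\nu D'$ has norm less than $1$ both on $H^{1/2}$
and on $H^1$. The Neumann series then shows that $\chi F\in H^1$. \qed

\begin{thebibliography}{99}

\bibitem{Al} G. Alessandrini, Singular solutions of elliptic equations and the determination of
conductivity by boundary measurements, {\it J. Differential Equations} 84, 252--272, 1990.

\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial
differential equations or inequalities of second order, {\it J. Math. Pures Appl.} 36, 235--249,
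1957.

\bibitem{AP} K. Astala, L. P\"aiv\"arinta, Calder\'on's inverse conductivity problem in the plane,
{\it Ann. of Math.} 163, 265--299, 2006.

\bibitem{BLRR} L. Baratchart, J. Leblond, S. Rigat, E. Russ, Hardy spaces of the conjugate
Beltrami equation, {\it J. Funct. Anal.} 259, 384--427, 2010.

\bibitem{BC} B. Berndtsson, Ph. Charpentier, A Sobolev mapping property of the Bergman kernel,
{\it Math. Z.} 235, 1--10, 2000.

\bibitem{BN} L. Bers, L. Nirenberg, On a representation theorem for linear elliptic systems with
discontinuous coefficients and its applications, {\it Convegno internazionale sulle equazioni
lineari alle derivate parziali} (Trieste, 1954), Cremonese, Roma, 1955.

\bibitem{Hol} {\it Boundary measurements and unique continuation for scalar H\"older
conductivities}, preprint, arXiv:2612.10207, 2026.

\bibitem{BU} R. M. Brown, G. Uhlmann, Uniqueness in the inverse conductivity problem for nonsmooth
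conductivities in two dimensions, {\it Comm. Partial Differential Equations} 22, 1009--1027, 1997.

\bibitem{Bu} A. L. Bukhgeim, Recovering a potential from Cauchy data in the two-dimensional case,
{\it J. Inverse Ill-Posed Probl.} 16, 19--33, 2008.

\bibitem{Ca} A. P. Calder\'on, On an inverse boundary value problem, {\it Seminar on Numerical
Analysis and its Applications to Continuum Physics}, Soc. Brasil. Mat., 65--73, 1980.

\bibitem{De} J.-P. Demailly, {\it Complex analytic and differential geometry}, Institut Fourier,
Grenoble, 2012.

\bibitem{Fe} A. Feizmohammadi, The planar Calder\'on problem for $L^p$ potentials, preprint,
arXiv:2609.28047, 2026.

\bibitem{Fr} E. Francini, Recovering a complex coefficient in a planar domain from the
Dirichlet-to-Neumann map, {\it Inverse Problems} 16, 107--119, 2000.

\bibitem{GN} P. G. Grinevich, R. G. Novikov, Moutard transforms for the conductivity equation,
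{\it Lett. Math. Phys.} 109, 2209--2222, 2019.

\bibitem{Ho} L. H\"ormander, $L^2$ estimates and existence theorems for the $\db$ operator,
{\it Acta Math.} 113, 89--152, 1965.

\bibitem{HW} L. H\"ormander, J. Wermer, Uniform approximation on compact sets in $\C^n$,
{\it Math. Scand.} 23, 5--21, 1968.

\bibitem{IVV} T. Iwaniec, G. Verchota, A. Vogel, The failure of rank-one connections,
{\it Arch. Ration. Mech. Anal.} 163, 125--169, 2002.

\bibitem{LTV} E. Lakshtanov, J. Tejero, B. Vainberg, Uniqueness in the inverse conductivity problem
for complex-valued Lipschitz conductivities in the plane, {\it SIAM J. Math. Anal.} 49, 3766--3775,
2017.

\bibitem{Me} V. Z. Meshkov, On the possible rate of decay at infinity of solutions of second order
partial differential equations, {\it Math. USSR Sbornik} 72, 343--361, 1992.

\bibitem{Mi} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in
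self-adjoint divergence form with H\"older continuous coefficients, {\it Arch. Ration. Mech. Anal.}
54, 105--117, 1974.

\bibitem{Mo} C. B. Morrey, {\it Multiple integrals in the calculus of variations}, Springer, 1966.

\bibitem{Na} A. Nachman, Global uniqueness for a two-dimensional inverse boundary value problem,
{\it Ann. of Math.} 143, 71--96, 1996.

\bibitem{OA} OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions,
preprint, github.com/openai/math, September 2026.

\bibitem{Pl} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential
equation, {\it Bull. Acad. Polon. Sci.} 11, 95--100, 1963.

\bibitem{Po} I. Pombo, CGO-Faddeev approach for complex conductivities with regular jumps in two
dimensions, {\it Inverse Problems} 36, 2020.

\bibitem{TT} I. A. Taimanov, S. P. Tsarev, Two-dimensional rational solitons and their blowup via the
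Moutard transformation, {\it Theoret. and Math. Phys.} 157, 1525--1541, 2008.

\bibitem{Tr} H. Triebel, {\it Theory of function spaces}, Birkh\"auser, 1983.

\end{thebibliography}
\end{document}
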